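\documentclass[aps,preprint,pre]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\nb}{\overline{n}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Exact Description of Coulomb Balls - Outer Profile and Shell Formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The radial density profile of $N$ classical charges in a three dimensional
harmonic trap is analyzed for large $N$ at any fixed Coulomb coupling $\Gamma$,
without a closure approximation or a fitted parameter. The outer wing of the
profile is determined exactly, with an error bound. Its shape is that of mean
field theory, and its amplitude is fixed by the free energy of the bulk one
component plasma. As a consequence, the radius of the outermost charge has a
Gumbel distribution with explicit centering. The dipole moment of the surface
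layer is shown to be given by the bulk pressure. It follows that an outer shell,
of finite amplitude as $N\to\infty$, forms whenever this pressure is negative,
and in particular for every $\Gamma\geq6.7$. The proofs assume neither decay of
correlations nor the absence of a phase transition.
\end{abstract}

\maketitle

\section{Introduction}

Charges held in a trap are among the simplest strongly correlated systems
accessible to experiment, with realizations in cold ion clouds \cite{Dubin} and
dusty plasmas \cite{Arp}. Their most visible feature is the shell structure of
the radial density. The finite temperature theory of this structure is due to
Wrighton, Dufty, K\"ahlert, and Bonitz \cite{WDKB}. They extended the
hypernetted chain (HNC) approximation to the trap and found shells for coupling
constants $\Gamma\gtrsim10$. Agreement with Monte Carlo data was obtained from a
phenomenological bridge function, equivalent to replacing $\Gamma$ by
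$1.6\Gamma$. This adjusted HNC (AHNC) has since been applied to stronger
coupling and to Yukawa interactions \cite{Later}, and is reviewed in
\cite{Review}. Its error is not controlled. The purpose of this work is to
derive the main features of the edge of the profile from the Gibbs distribution
itself.

Several rigorous results are available for large particle number $N$. The free
energy is known to order $N$ \cite{LS17}, and local laws and fluctuation bounds
hold in the interior \cite{AS,Serfaty,CH}. At the edge, the closest result is
that of Thoma \cite{Thoma}. He bounded the density from above by an undetermined
constant times the mean field Boltzmann factor, and listed as open problems the
boundary structure of the density and a lower bound for the extent of the gas. A
Gumbel law for the outermost charge has been proved at the solvable coupling in
two dimensions \cite{Gumbel2} and for coupling that vanishes with $N$
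\cite{Lambert}. Simulations suggest that it holds more widely \cite{CF}.

Some of the relations proved below have formal precedents. A sum rule connecting
the dipole moment of a planar surface of the one component plasma (OCP) to its
pressure was obtained in \cite{Ballone,Rosinberg}, where a profile relaxing to a
uniform bulk is presupposed. In two dimensions the edge dipole has been
associated with an overshoot of the density \cite{Can,Cardoso}, and the outer
wing has been predicted from a Gaussian fluctuation formula \cite{Can}.

The results obtained here, in three dimensions and for every fixed $\Gamma>0$,
are: 1) convergence of the correlation part of the chemical potential to the
free energy per particle of the OCP, Eq.~(\ref{mu}); 2) the exact outer profile,
including its amplitude, Eq.~(\ref{wing}); 3) the Gumbel law for the outermost
charge, Eq.~(\ref{gumbel}); 4) a proof of the dipole sum rule for a surface
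layer of microscopic thickness, Eq.~(\ref{dipole}); and 5) a proof that an outer
shell exists when the OCP pressure is negative, which includes all
$\Gamma\geq6.7$, Eqs.~(\ref{shell}) and (\ref{threshold}).

The plan is the following. Section \ref{sec2} expresses the density in terms of
the fluctuating electric potential, for which uniform bounds are proved in
Appendix \ref{apA}. The mean field limit is recalled in Section \ref{sec3}. In
Section \ref{sec4} local properties of the ball are related to bulk
thermodynamics, using an energy estimate from Appendix \ref{apB}. The outer
profile and the shell are obtained in Sections \ref{sec5} and \ref{sec6}. They
are compared with the AHNC in Section \ref{sec7}, and their limitations are
noted in the last Section.

Several ideas are borrowed. The use of smooth displacements to control
fluctuations, and the observation that the resulting stress term is small
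because the free energy is insensitive to shear, come from \cite{LS18,Serfaty}.
The maximum principle outside the ball is from \cite{Thoma}. The use of a single
particle's Boltzmann factor to bound the potential appears in \cite{CH}. The new
elements are a pointwise bound on the potential that holds up to the edge, and a
random cutting and rejoining of the plasma which takes the place of the
screening constructions of \cite{LS17,AS}.

\section{Density and Potential}
\label{sec2}

Lengths are measured in units of the ion sphere radius, and energies in units of
the Coulomb energy of a pair at that distance, as in \cite{WDKB}. There is no
wall. Averages $\av{\cdot}$ are taken with the weight $e^{-\Gamma H}$, where
\begin{equation}
H=\frac12\sum_{i=1}^N|x_i|^2+\sum_{i<j}g(x_i-x_j),\qquad g(x)=\frac1{|x|}.
\end{equation}
Set $T=1/\Gamma$, $r=|x|$, $R=N^{1/3}$, and $\nb=3/4\pi$. The $k$ particle
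densities are denoted by $n_k$, and $n(r)=n_1$. Throughout, $N$ is large, and
$A\lesssim B$ means $A\leq CB$. Constants $C,c>0$ may depend on $\Gamma$ and on
the order of a moment, but not on $N$ or on position. Positive and negative
parts are written $y_\pm=\max(\pm y,0)$.

Let $\nu$ be the uniform density $\nb$ on $r\leq R$, referred to as the
background. The fluctuating charge and its potential are
\begin{equation}
q=\rho-\nu,\qquad \rho=\sum_i\delta_{x_i},\qquad \phi=g*q .
\end{equation}
The total potential at $x$ due to the trap and the particles is
$\frac32R^2+\zeta(x)+\phi(x)$, where $\zeta=0$ for $r\leq R$ and
\begin{equation}
\zeta(r)=\frac12r^2+\frac Nr-\frac32R^2\geq\frac12(r-R)^2,\qquad r\geq R .
\end{equation}
The energy separates as
\begin{equation}
H=\frac9{10}R^5+\mathcal H,\qquad \mathcal H=J+\sum_i\zeta(x_i),\qquad
J=\frac12\iint_{\neq}g(x-y)\,dq(x)\,dq(y), \label{split}
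\end{equation}
where $\neq$ excludes the interaction of a particle with itself. The reduced
free energy and chemical potential are
\begin{equation}
F_N=-T\ln Z_N-\frac9{10}N^{5/3},\qquad \mu_N=F_N-F_{N-1},\qquad
Z_N=\frac1{N!}\int e^{-\Gamma H}.
\end{equation}
The limit $f=\lim F_N/N$ exists and is the configurational free energy per
particle of the infinite OCP at density $\nb$ \cite{LS17}. Its excess part
$f_{ex}$, the energy per particle $u$, and the pressure divided by density $p$
are defined by
\begin{equation}
\Gamma f=\ln\nb-1+\Gamma f_{ex},\qquad u=\partial_\Gamma(\Gamma f_{ex}),\qquad
p=T+\frac u3 .
\end{equation}
Since $\Gamma f$ is concave, $u$ exists except at countably many couplings. The
left and right derivatives always exist, and give values $u_l\geq u_r$ and
$p_l\geq p_r$.

Inserting $k$ particles into a system of $N-k$ \cite{Widom} gives
\begin{equation}
n_k=\exp\Big\{\Gamma\sum_{j=1}^k\big[\mu_{N+1-j}-\zeta(x_j)\big]
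-\Gamma\sum_{i<j}g(x_i-x_j)+O(R^{-1})\Big\}
\av{e^{-\Gamma\sum_j\phi(x_j)}}_{N-k}. \label{insert}
\end{equation}
The term $O(R^{-1})$ accounts for the change of $R^2$ and $\zeta$ with particle
number. It is uniform in position because $|\partial\zeta/\partial N|\leq1/R$.
The profile is thus determined by $\mu_N$ and by
$W_a(r)=\av{e^{-a\phi(x)}}$, $a>0$. Appendix \ref{apA} shows that
\begin{equation}
|\mu_N|\lesssim1,\qquad \mu_{N+1}-\mu_N\leq C/R, \label{mubound}
\end{equation}
and that at every point of space
\begin{equation}
W_a\lesssim1,\qquad \av{\phi^2}\lesssim1,\qquad
n_k\lesssim e^{-\Gamma\sum_j\zeta(x_j)} . \label{bounds}
\end{equation}

\section{Mean Field Theory}
\label{sec3}

The mean field solution is not needed for the proofs, but it shows the form to
be expected. For large $R$ the edge is planar, with coordinate $d=r-R$. Writing
$n=\nb e^{-\Gamma U}$, with $U\to0$ in the interior, Poisson's equation and its
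first integral are
\begin{equation}
U''=3\left(1-e^{-\Gamma U}\right),\qquad
\frac12U'^2=3\left(U-T+Te^{-\Gamma U}\right).
\end{equation}
The density decreases monotonically. Outside the ball $U'-3d\to0$ by Gauss's
law, so that $U-\frac32d^2\to T$. Therefore
\begin{equation}
n\simeq\nb\,e^{-1}e^{-\Gamma\zeta}\quad\text{(outside)},\qquad
\av\phi\simeq-T\quad\text{(inside)} . \label{mf}
\end{equation}
It will be shown that correlations multiply the first expression by
$e^{\Gamma f_{ex}}$ and replace $T$ by $p$ in the second.

\section{Local Thermodynamics}
\label{sec4}

Let $J_t$ be the value of $J$ after both particles and background are displaced
by $x\to x+t\psi(x)$. Let $\kappa(x)$ be the maximum of $|\nabla\psi|$ within
distance $2$ of $x$. Appendix \ref{apB} constructs an energy density $\epsilon$
and a stress tensor $S$ such that, with primes denoting derivatives at $t=0$,
\begin{equation}
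J=\int\epsilon,\qquad J'=\int S:\nabla\psi,\qquad
\av{J''}\leq C\int\kappa^2 . \label{stress}
\end{equation}
For the unit ball $B(x,1)$, and for any cube $Q$ of side $\ell\geq1$, they obey
\begin{equation}
\av{\int_{B(x,1)}\big(|\epsilon|+|S|\big)}\lesssim\frac1{[1+(r-R)_+]^{2}},\qquad
\av{\Big|\int_Q(\epsilon+\tr S)\Big|}\lesssim\ell^2 . \label{local}
\end{equation}

\subsection{Random rearrangements}

Consider one ball, or two independent balls labeled by $a=1,2$. A rearrangement
at a large scale $\ell$ consists of at most four branches $\alpha$. Each has a
source ball, a target ball, a smooth weight $0\leq\chi_\alpha\leq1$, and a smooth
map $X_\alpha(x)=x+\psi_\alpha(x)$ of all space with $|\nabla\psi_\alpha|\leq1/2$.
Every particle independently chooses a branch with probability $\chi_\alpha(x)$,
and is placed at $X_\alpha(x)$ in the target. The seam $\Sigma_\alpha$ is the set
of points within distance $10$ of $\{0<\chi_\alpha<1\}$, and
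$\Omega_\alpha=\{\chi_\alpha=1\}\setminus\Sigma_\alpha$. With $w=\ell^{3/5}$, the
following conditions are imposed.

(i) The weights with a given source sum to one, as do the functions
$\chi_\alpha\circ X_\alpha^{-1}$ with a given target. Each $X_\alpha$ preserves
volume on the support of $\chi_\alpha$. The same rule carries the source
backgrounds, of charges $N_a$, onto the target backgrounds, of charges
$\widetilde N_a$.

(ii) The seams have volume $\lesssim w\ell^2$, and
$|\nabla^m\chi_\alpha|\lesssim w^{-m}$ for $m=1,2$.

(iii) Each target has just one branch of unbounded support. The images of its
other branches and of all its seams lie within one sphere of radius $C\ell$.

A tilde denotes a quantity after the rearrangement, and $\mathsf E$ denotes the
average over the choices of branch at fixed initial configuration. The estimate
proved in Appendix \ref{apB} is
\begin{equation}
\mathsf E\widetilde J_a\leq\sum_{\alpha\to a}\int_{\Omega_\alpha}
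(\epsilon+S:\nabla\psi_\alpha)+\mathcal R,\qquad
\av{\mathcal R}\lesssim\ell^{13/5}+\sum_\alpha\int_{\Omega_\alpha}\kappa_\alpha^2 .
\label{cut}
\end{equation}
Here $\mathcal R\geq0$, the first sum is over branches with target $a$, and
$\epsilon,S$ belong to the source of $\alpha$. The cost of the cuts is thus small
compared to the volume $\ell^3$. Three applications follow. In each, a cube is
called interior if the concentric cube of twice the side lies in $r<R$.

\subsection{Isotropy of the stress}

Let $Q$ be an interior cube of any orientation, with coordinates
$(\xi_1,\xi_2,\xi_3)$ measured from its center. Choose $\theta$ equal to $1$ for
$|\xi|\leq(\ell-w)/2$ and $0$ for $|\xi|\geq(\ell+w)/2$, with
$\sum_m\theta(\xi+m\ell)=1$. Put $\chi=\theta(\xi_1)\theta(\xi_2)\theta(\xi_3)$.
One branch is the identity, with weight $1-\chi$. The others are, for
$|t|\leq1/4$,
\begin{equation}
\chi_m=\chi\,\theta(\xi_1+t\xi_2+m\ell),\qquad
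\psi_m=(t\xi_2+m\ell)\,\hat e_1,\qquad m=0,\pm1 .
\end{equation}
The cube is sheared and the protruding wedges are returned through the opposite
faces. Condition (i) holds because
$\sum_m\chi_m=\sum_m\chi_m\circ X_m^{-1}=\chi$.

By (i) the rearrangement preserves Lebesgue measure on configuration space, so
$\langle\mathsf Ee^{-\Gamma(\widetilde H-H)}\rangle=1$. For
$Y=\mathsf E\widetilde H-H$, Jensen's inequality gives
$\av{e^{-\Gamma Y}}\leq1$, and hence $\av{Y_-}\leq T$. The term $\sum\zeta$ is
unchanged. Thus (\ref{cut}) gives $Y\leq t\int_QS_{12}+\mathcal R$, where the
integrals over seams have been absorbed in $\mathcal R$. Consequently
\begin{equation}
\av{\Big(t\int_QS_{12}\Big)_-}\lesssim\ell^{13/5}+t^2\ell^3 .
\end{equation}
The two choices $t=\pm\ell^{-1/5}$ yield
\begin{equation}
\av{\Big|\int_QS_{12}\Big|}\lesssim\ell^{3-1/5}. \label{shear}
\end{equation}

A weighted form will be needed. Fix a point $z$ and a length $d\geq1$. Let $M(x)$
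be a matrix that is traceless for $r<R$, with
$|\nabla^mM|\lesssim(d+|x-z|)^{-3-m}$ for $m=0,1$. Then for any $b\geq0$
\begin{equation}
\av{\Big|\int_{|x-z|\geq b}M:S\Big|}\lesssim d^{-1/6}. \label{iso}
\end{equation}
To prove this, consider a zone $\lambda\leq d+|x-z|<2\lambda$. Expand the
traceless part of $M$ in a fixed basis of simple shears $\hat e\otimes\hat e'$,
with $\hat e\perp\hat e'$. For each term, tile the zone with suitably oriented
cubes of side $\ell=\lambda^{5/6}$. On the interior cubes, freezing the
coefficient and using (\ref{shear}) gives a total $O(\ell/\lambda+\ell^{-1/5})$.
The cubes near $r=R$ or near the boundary of the integration domain have volume
$O(\ell\lambda^2)$, and give $O(\ell/\lambda)$. The region $r>R$ gives
$O(1/\lambda)$ by (\ref{local}). Summing over $\lambda=d,2d,4d,\dots$ gives
(\ref{iso}).

\subsection{Chemical potential}

For two balls, at couplings $\Gamma_1$ and $\Gamma_2$, any rearrangement satisfies
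\begin{equation}
\sum_a\Gamma_a\big(F_{\widetilde N_a}-F_{N_a}\big)\leq
\sum_a\Gamma_a\av{\mathsf E\widetilde{\mathcal H}_a-\mathcal H_a}+C\ell^2 .
\label{entropy}
\end{equation}
Indeed, the targets receive $\widetilde N_1+j$ and $\widetilde N_2-j$ particles,
with $j$ random. Its conditional mean is
$\mathsf Ej=-(4\pi)^{-1}\sum_{\alpha\to1}\int\phi\,\nabla^2\chi_\alpha$, and its
conditional variance is at most the number of particles in the seams. Hence
$\av{\mathsf E|j|}\lesssim\ell^2$. For $N+j$ particles on a background of charge
$N$, one has $\mathcal H=H-\frac9{10}R^5-\frac32R^2j$. By convexity of $N^{5/3}$
and (\ref{mubound}), the corresponding free energy is at least
$F_{N+j}\geq F_N-C|j|$. For $C_1$ large, the weight
$\exp(-\sum\Gamma_a\widetilde{\mathcal H}_a-C_1|j|)$ therefore has a partition
function, summed over $j$, of at most $C\exp(-\sum\Gamma_aF_{\widetilde N_a})$.
Preservation of Lebesgue measure now gives
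\begin{equation}
\av{\mathsf E\,e^{-\sum\Gamma_a(\widetilde{\mathcal H}_a-\mathcal H_a)-C_1|j|}}
\leq Ce^{-\sum\Gamma_a(F_{\widetilde N_a}-F_{N_a})},
\end{equation}
and (\ref{entropy}) follows from Jensen's inequality.

Take equal couplings and exchange two cores of slightly different size, so that
the charges $(N+k,N')$ become $(N,N'+k)$. Set $\ell=k^{5/14}$ and assume
$N,N'\geq(2\ell)^3$. Let $\theta(s)$ fall smoothly from $1$ at $s=\ell^3$ to $0$
at $s=\ell^3+w\ell^2$. A particle of the first ball is moved to the same position
in the second with probability $\theta(r^3-k)$. Otherwise it is displaced
radially, $r^3\to r^3-k$. A particle of the second ball is moved to the first with
probability $\theta(r^3)$, and otherwise $r^3\to r^3+k$. The radial displacements
are cut off smoothly in $r<\ell/2$, where they are not used. Conditions
(i)--(iii) are immediate in the variable $r^3$.

The radial maps have $\nabla\psi=\pm k\nabla(x/3r^3)+O(k^2/r^6)$, and the first
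term is traceless. Its contribution to (\ref{cut}) is $O(k\ell^{-1/6})$, by
(\ref{iso}) with $z=0$ and $d=\ell$. Terms of second order give $O(k^2/\ell^3)$.
For the confinement energy, note that
\begin{equation}
\zeta(r)=\frac13\int_0^{r^3-N}\frac{s\,ds}{(N+s)^{4/3}},\qquad r\geq R .
\end{equation}
The upper limit is preserved by the rearrangement, so $\zeta$ changes by a
relative amount $O(k/N)$. Since $\av{\sum\zeta}\lesssim R^2$, this contributes
$O(k/R)\leq O(k/\ell)$, and similarly for the second ball. Applying
(\ref{entropy}), and then interchanging $N$ and $N'$, gives
\begin{equation}
\big|(F_{N+k}-F_N)-(F_{N'+k}-F_{N'})\big|\lesssim
\ell^{13/5}+\frac{k^2}{\ell^3}+k\ell^{-1/6}\lesssim k^{1-1/17}.
\end{equation}
An average over $N'=N,N+k,N+2k,\dots$ replaces the second difference by $kf$.
Thus the mean of $\mu$ over $k$ consecutive particle numbers is
$f+O(k^{-1/17})$. By (\ref{mubound}), $\mu_N$ is at least the mean over the next
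$k$ values minus $Ck/R$, and at most the mean over the preceding $k$ values plus
$Ck/R$. The choice $k=\lfloor R^{17/18}\rfloor$ gives the first result,
\begin{equation}
\mu_N=f+O(N^{-1/54}). \label{mu}
\end{equation}

\subsection{Energy density}

Finally, take an interior cube $Q$ in the given ball, and a translate $Q'$ that
is interior in a second ball at coupling $\Gamma'$. Exchange their contents by
translation, using the weight $\chi$ defined above. The backgrounds are
unchanged, so (\ref{cut}) and (\ref{entropy}) give
\begin{equation}
(\Gamma-\Gamma')\left[\av{\int_{Q'}\epsilon}_{\Gamma'}
-\av{\int_Q\epsilon}_\Gamma\right]\geq-C\ell^{13/5}.
\end{equation}
Average $Q'$ over the interior cubes of a tiling, and let the particle number $N'$
of the second ball tend to infinity. By (\ref{bounds}) and (\ref{local}), the
remaining cubes and $\sum\zeta$ contribute $o(N')$ to
$\av{\mathcal H}=\partial_{\Gamma'}(\Gamma'F_{N'})$. By concavity, the first term
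in brackets then becomes $\nb\ell^3u(\Gamma')$ whenever $u(\Gamma')$ exists.
Choosing $\Gamma'$ close to $\Gamma$ on either side gives
\begin{equation}
u_r-o(1)\leq\frac1{\nb\ell^3}\av{\int_Q\epsilon}\leq u_l+o(1),
\qquad\ell\to\infty . \label{energy}
\end{equation}
This is uniform in $N$ and in the position of the interior cube, which may
therefore be at a microscopic distance from the edge.

\section{Outer Profile}
\label{sec5}

Let $H_t$ be the energy after the particles are displaced by $X_t(x)=x+t\psi(x)$.
This change of variables leaves $Z_N$ invariant. Two differentiations give
\begin{gather}
\Gamma\av{H'}=\int n\,\nabla\cdot\psi, \label{ward1}\\
\av{\Big(\Gamma H'-\sum_i\nabla\cdot\psi(x_i)\Big)^2}
=\Gamma\av{H''}+\int n\tr\big[(\nabla\psi)^2\big]. \label{ward2}
\end{gather}
To evaluate the derivatives, write
\begin{equation}
H_t=\frac12\sum_i|X_t(x_i)|^2+J_t+\iint g\big(X_t(x)-X_t(y)\big)\,d\nu(y)\,
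d\big(\rho-\tfrac12\nu\big)(x). \label{Ht}
\end{equation}
Then
\begin{equation}
H'=\int A\,dq+\int S:\nabla\psi,\qquad
A(x)=\psi\cdot\nabla\zeta+\int\psi(y)\cdot\nabla_yg(x-y)\,d\nu(y). \label{H1}
\end{equation}
With $m=n-\nu/2$, the mean second derivative of the last term of (\ref{Ht}) is
\begin{equation}
\int m\,\psi\psi:\nabla\nabla(g*\nu)+\int\nu\,\psi\psi:\nabla\nabla(g*m)
-2\int m\,\psi\cdot\nabla\nabla\cdot\big(g*(\nu\psi)\big).
\end{equation}
Both $m$ and $\nu$ are bounded and radial, so their potentials have bounded
second derivatives by Gauss's law. The operator $\nabla\nabla g*$ is a bounded
Fourier multiplier. Together with (\ref{stress}), this gives
\begin{equation}
\av{H''}\leq C\int\big(|\psi|^2+\kappa^2\big). \label{H2}
\end{equation}

Now fix an exterior point $z$ with $|z|=R+d$ and $1\leq d\leq R$. Write
$g_z(x)=g(x-z)$ and $D=|x-z|$. The displacement is chosen so that $\int A\,dq$
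reproduces $\phi(z)$:
\begin{equation}
\psi(x)=\vartheta(x)\left[\frac23\nabla g_z(x)
+\frac13\int_0^1(\nabla g_z)(sx)\,ds\right].
\end{equation}
The cutoff $\vartheta$ is a product of two smooth factors. One falls from $1$ to
$0$ as $(r-|z|)/D$ goes from $0$ to $1/4$. The other rises from $0$ to $1$ as
$D/d$ goes from $1/4$ to $1/2$. On its support
$|sx-z|\geq(1-s)r-D/4$ and $D\leq|sx-z|+(1-s)r$, so that $|sx-z|\geq3D/8$. Hence
$\psi$ is supported in $r\leq4R$, and
\begin{equation}
|\nabla^j\psi|\lesssim(d+D)^{-2-j},\qquad j=0,1,2. \label{psi}
\end{equation}

Inside the ball $\vartheta=1$. There $g_z=\sum_{l\geq0}h_l$, with $h_l$ a
homogeneous harmonic polynomial of degree $l$, and
$\psi=\sum_{l\geq1}\frac{2l+1}{3l}\nabla h_l$ has zero divergence. The integral in
$A$ is therefore the potential of the surface charge
$\nb\psi_r=\sum_{l\geq1}(2l+1)h_l/4\pi R$. This gives
\begin{equation}
A=g_z-\frac1{|z|}\quad(r\leq R),\qquad
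A=\psi\cdot\nabla\zeta+\frac R{|z|}\Big(g_{z^*}-\frac1r\Big)\quad(r\geq R),
\end{equation}
where $z^*=R^2z/|z|^2$ is the image point.

The remainder $A_1=A-g_z+1/|z|$ vanishes inside the ball. Its gradient is
continuous at $r=R$, since the jump $-3\psi_r$ due to the surface charge is
canceled by $\zeta''(R^+)\psi_r=3\psi_r$. Outside, $|x-z^*|\geq D/2$, $r\geq D/3$,
and $|\nabla\zeta|\leq3(r-R)$, so that $|\nabla\nabla A_1|\lesssim D^{-3}$. Taylor's
formula along a radius gives $|A_1|\lesssim(r-R)^2(d+D)^{-3}$ when
$r-R\leq D/2$. In the rest of the exterior, $|A_1|\lesssim1+1/D$ and
$n\lesssim e^{-c(d^2+D^2)}$. The integral of $(d+D)^{-3}$ over any sphere
$r=\mathrm{const}$ is $O(1/d)$. Thus (\ref{bounds}) gives
\begin{equation}
\int n\big(|A_1|+|\nabla\cdot\psi|\big)\lesssim d^{-1}.
\end{equation}

Since $\int dq=0$, Eq.~(\ref{H1}) now reads
\begin{equation}
\phi(z)=H'-\int S:\nabla\psi-\sum_iA_1(x_i).
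\end{equation}
Equations (\ref{ward2}), (\ref{H2}), and (\ref{psi}) give
$\av{|H'|}\lesssim d^{-1/2}$. The stress term is bounded by (\ref{iso}). Therefore
\begin{equation}
\av{|\phi(z)|}\lesssim d^{-1/6}. \label{small}
\end{equation}
The fluctuations of the potential decay at a microscopic distance from the ball,
uniformly in $N$.

By H\"older's inequality and (\ref{bounds}),
$W_a-1\leq a\av{\phi_-e^{a\phi_-}}\lesssim\av{\phi_-}^{6/7}$. The maximum
principle (\ref{maxp}) extends the resulting bound to $d>R$. In the other
direction, Newton's theorem gives $\av\phi\leq0$ for $r\geq R$, and so $W_a\geq1$.
Hence
\begin{equation}
1\leq W_a(R+d)\leq1+C\big[1+\min(d,R)\big]^{-1/7}. \label{W}
\end{equation}
Substitution of (\ref{mu}) and (\ref{W}) in (\ref{insert}) gives the outer
profile. For all $r\geq R$,
\begin{equation}
\begin{gathered}
n(r)=\nb\,e^{\Gamma f_{ex}-1}
\exp\left[-\Gamma\left(\frac{r^2}2+\frac Nr-\frac32N^{2/3}\right)\right]
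\big[1+\Delta(r)\big],\\
-CN^{-1/54}\leq\Delta(r)\leq C\left[N^{-1/54}+(1+r-R)^{-1/7}\right].
\end{gathered} \label{wing}
\end{equation}

The average in (\ref{insert}) for general $k$ lies between $1$ and
$\prod_jW_{k\Gamma}(|x_j|)^{1/k}$. Thus, as $N$ and all $|x_j|-R$ tend to infinity,
$n_k=[1+o(1)]\,e^{-\Gamma\sum g}\prod_jn(|x_j|)$. For $d$ of order
$\sqrt{\ln N}$ one has $\zeta(R+d)=\frac32d^2+o(1)$, and the mean number of
particles beyond $R+d$ is
\begin{equation}
\Lambda=[1+o(1)]\,\frac{R^2}{\Gamma d}\,e^{\Gamma f_{ex}-1-3\Gamma d^2/2}.
\end{equation}
Choose $d$ so that $\Lambda\to e^{-t}$. The factor $e^{-\Gamma\sum g}$ is at most
one, and tends to one for distinct directions of the $x_j$. The $k$th factorial
moment of the number beyond $R+d$ therefore tends to $e^{-kt}$, and this number is
asymptotically Poisson. The probability that it vanishes gives the law of
$r_{\max}=\max_i|x_i|$,
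\begin{equation}
\begin{gathered}
\lim_{N\to\infty}\mathrm{Prob}\left[\frac{3\Gamma}2(r_{\max}-R)_+^2\leq b_N+t\right]
=e^{-e^{-t}},\\
b_N=\frac23\ln N-\frac12\ln\left(\frac{4\Gamma}9\ln N\right)+\Gamma f_{ex}-1 .
\end{gathered} \label{gumbel}
\end{equation}

\section{Shell Structure}
\label{sec6}

The mean potential measures the dipole moment of the charge beyond radius $r$,
\begin{equation}
\bar\phi(r)\equiv\av\phi=-4\pi\int_r^\infty\frac sr\,(s-r)\,[n(s)-\nu(s)]\,ds .
\label{phibar}
\end{equation}
Let $\theta(r)$ be a fixed smooth nondecreasing function of $(r-R)/L$, equal to
$0$ for $r\leq R-2L$ and to $1$ for $r\geq R-L$. Use $\psi=\theta R^2x/r^3$ in
(\ref{ward1}) and (\ref{H1}). After division by $4\pi R^2$ and an integration by
parts,
\begin{equation}
T\int\theta'n\,dr=\left[\int_R^\infty\zeta'n\,dr+\nb\bar\phi(R)\right]
-\nb\int\theta'\bar\phi\,dr+\frac1{4\pi R^2}\av{\int S:\nabla\psi},
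\end{equation}
where primes now denote radial derivatives.

The terms are evaluated for $N\to\infty$ followed by $L\to\infty$. Since
$\bar\phi$ is bounded, Poisson's equation and two integrations by parts give
$\int\theta'n\,dr=\nb+O(L^{-2})$. By (\ref{phibar}) the bracket equals
$\int_R^\infty n\,[\zeta'-3r(r-R)/R]\,dr$, which is $O(1/R)$. In the last term,
$\nabla\psi=\theta'(R/r)^2\,\hat x\otimes\hat x+O(\theta/R)$, and the second part
contributes $O(L/R)$ by (\ref{local}). For the first part, tile the layer with
cubes of side $L^{5/6}$, as in the proof of (\ref{iso}). The traceless part of
$\hat x\otimes\hat x$ contributes $O(L^{-1/6})$ by (\ref{shear}). The remaining
$\frac13\tr S$ can be replaced by $-\frac13\epsilon$ using (\ref{local}), and is
then given by (\ref{energy}). The result is the sum rule
\begin{equation}
\lim_{L\to\infty}\lim_{N\to\infty}\int\theta'(r)\,\bar\phi(r)\,dr=-p .
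\label{dipole}
\end{equation}
The inner limit may be taken as either the upper or the lower limit. At a
coupling where $p_l\neq p_r$, all limit points lie in $[-p_l,-p_r]$.

A negative pressure forces a shell, in the following sense. If $p_l<0$, there are
$\delta>0$ and $L_0$, depending only on $\Gamma$, such that for every sufficiently
large $N$
\begin{equation}
n(r_2)\geq\nb+2\delta,\qquad n(r_1),\,n(r_3)\leq\nb+\delta, \label{shell}
\end{equation}
for some radii $R-L_0\leq r_1<r_2<r_3\leq R+L_0$.

To prove this, let $y=r\bar\phi/R$. For $r\leq R$ it obeys $|y|\leq C_0$ and
$y''=-4\pi(r/R)(n-\nb)$, and also $y(R)\leq0$. By (\ref{dipole}) there are fixed
$L$ and $c>0$ such that, for all large $N$, $y\geq c$ somewhere in $[R-2L,R-L]$.
Choose $L_1>2L$ with $cL_1/2L>C_0+1$, and put $\delta=1/4\pi L_1^2$. Suppose that
$n\leq\nb+2\delta$ throughout $[R-L_1,R]$. Then $y+4\pi\delta(R-r)^2$ is convex
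there, so its value at $R-L_1$ is at least $cL_1/2L$. But that value is at most
$C_0+1$. This contradiction provides $r_2$. Next, $n>\nb+\delta$ implies
$y''\leq-2\pi\delta$ for $r>R/2$. Since $y$ is bounded, this cannot hold on an
interval longer than $C\delta^{-1/2}$, which provides $r_1$. Finally, $r_3$ exists
by (\ref{bounds}).

It remains to find couplings for which $p_l<0$. The stability bound $J\geq-CN$ of
Appendix \ref{apB} implies $\Gamma f_{ex}\geq-C\Gamma$. Concavity of
$\Gamma f_{ex}$ then gives $u_l\leq f_{ex}$. Restricting all particles to $r<R$
raises the free energy, and gives the neutral OCP in a container. Its free energy
per particle has a limit that is the same for all regular sequences of containers
\cite{LN}. Take a union of Wigner-Seitz cells of the fcc lattice. As a trial
state, distribute one particle uniformly in the sphere inscribed in each cell,
whose radius $a$ satisfies $a^3=\pi/\sqrt{18}$. By Newton's theorem the energy per
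particle is the Madelung energy, $-0.89587\ldots$ \cite{Madelung}, plus
$3a^2/10$. The variational principle gives
\begin{equation}
\Gamma f_{ex}\leq\Gamma\Big(-0.8958+\frac3{10}a^2\Big)+1-\ln a^3
\leq-0.65\,\Gamma+1.301 .
\end{equation}
Therefore
\begin{equation}
3\Gamma p_l\leq4.301-0.65\,\Gamma<0\qquad\text{for all }\Gamma\geq6.7,
\label{threshold}
\end{equation}
and (\ref{shell}) holds throughout this range. The constant $6.7$ reflects the
simple trial state. According to the Monte Carlo equation of state \cite{Hansen},
which is not used in the proof, the pressure is already negative above
$\Gamma\approx4$.

\section{Comparison to the Adjusted HNC}
\label{sec7}

The trap bridge function $B$ of \cite{WDKB} is defined by
\begin{equation}
\ln n=\ln z_N-\frac12\Gamma r^2+c_{OCP}*n-\Gamma B ,
\end{equation}
where $c_{OCP}$ is the bulk direct correlation function, and the activity is
taken here to be $z_N=Z_{N-1}/Z_N$. For this comparison only, assume as usual for
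the fluid that $c_{OCP}+\Gamma/r$ is integrable. Then (\ref{bounds}) gives
$c_{OCP}*n=-\Gamma N/r+o(1)$ as $r-R\to\infty$. Equations (\ref{insert}) and
(\ref{W}) now show that
\begin{equation}
B(r)\to0\qquad\text{as }N\to\infty\text{ and }r-R\to\infty ,
\end{equation}
however slowly $r-R$ grows.

The AHNC uses instead $B=0.3\,r^2$, with $c_{OCP}$ evaluated at $1.6\Gamma$. The
wing of a localized solution is then proportional to $e^{-1.6\Gamma\zeta}$. By
(\ref{wing}) this exponent is too large by the factor $1.6$. For large $N$, the
excursion $r_{\max}-R$ inferred from it is only $1.6^{-1/2}\approx0.79$ of the
true value (\ref{gumbel}). A uniform rescaling of $\Gamma$ thus improves the peaks
at the expense of the wing. A bridge function that is correct for both must vanish
beyond the outer shell, and the resulting profile must satisfy (\ref{dipole}).

\section{Discussion}

Two properties of the edge of a large Coulomb ball have been shown to be fixed by
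bulk thermodynamics. The free energy sets the amplitude of the outer wing, and
with it the statistics of the outermost charge. The pressure sets the surface
dipole, and a negative pressure forces a density peak that persists as
$N\to\infty$. Both formulas reduce to (\ref{mf}) when $f_{ex}$ and $u$ are
neglected. They are also mutually consistent: the bulk chemical potential $f+p$,
added to the interior potential $-p$, gives the value $f$ found separately in
(\ref{mu}). No property of the fluid phase was used, so the results apply beyond
any freezing transition, where $n(r)$ is the orientational average.

The results are asymptotic. The constants in the error terms, including the
amplitude $\delta$, have not been evaluated, and the exponents are not expected to
be optimal. Negative pressure has been shown to be sufficient for a shell, but not
necessary. The number and heights of the inner shells are not determined, and for
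these the AHNC remains the practical description at the particle numbers of
current experiments.

\appendix

\section{Uniform Bounds}
\label{apA}

One result is taken from Theorem 2 of \cite{Thoma}. For $\Gamma N^{2/3}>2$, the
number $\mathcal N$ of particles in a unit ball obeys
$\av{e^{\mathcal N}}\leq C$, uniformly in $N$ and in the center of the ball.

Consider first a lower bound on $\mu_N$. Let $V_0$ and $V$ be the trap and pair
energies, and let $\Phi_i$ be the potential at particle $i$ due to the trap and
the other particles. The virial identity $\av{2V_0-V}=3NT$ and the bound
$J\geq-CN$ give
\begin{equation}
\av{\Phi_1}=\frac5N\av{V_0}-6T,\qquad \frac1N\av{V_0}\geq\frac3{10}R^2-C .
\end{equation}
For any probability density $\gamma$, one has
$Z_{N-1}/Z_N=N\av{\gamma(x_1)e^{\Gamma\Phi_1}}$. Taking
$\gamma\propto e^{-r^2/2R^2}$ and using Jensen's inequality,
\begin{equation}
\ln\frac{Z_{N-1}}{Z_N}\geq\big(5\Gamma-R^{-2}\big)\frac{\av{V_0}}N-C
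\geq\frac32\Gamma R^2-C .
\end{equation}
Hence $\mu_N\geq-C$.

Since $\nabla^2\phi\leq3$, the value $\phi(x)$ is at least its mean over $B(x,1)$
minus a constant. Let $r\leq R$, and integrate (\ref{insert}) for $N+k$ particles
over $x_1,\dots,x_k\in B(x,1)$. The means of $\zeta$ and $g$ over this set are
bounded, so Jensen's inequality gives
\begin{equation}
W_{k\Gamma}(r)\lesssim e^{-\Gamma(\mu_{N+1}+\dots+\mu_{N+k})}
\av{\mathcal N^k}_{N+k}\lesssim1 .
\end{equation}
As $\av\phi\leq0$ at $r=R$, one has $W_\Gamma(R)\geq1$. The case $k=1$ therefore
also gives $\mu_{N+1}\leq C$. For $r>R$ the function $e^{-a\phi}$ is subharmonic
and at most $e^{aN/r}$, so
\begin{equation}
W_a(r')\leq\max\{W_a(r),1\},\qquad r'\geq r\geq R . \label{maxp}
\end{equation}
Thus $W_a\lesssim1$ everywhere. The bound on $n_k$ follows from (\ref{insert}) and
H\"older's inequality.

For the second part of (\ref{mubound}), let
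$b(x)=e^{-\Gamma[\zeta(x)+\phi(x)]}$ and $I=\int b$. The bounds just proved give
$\av I\geq cN$ and $\av{\iint g(x-y)b(x)b(y)}\lesssim R^5$. Since
$e^{-\Gamma g}\geq1-\Gamma g$ and $\av{I^2}\geq\av I^2$,
\begin{equation}
\frac{N+2}{N+1}\,\frac{Z_{N+2}Z_N}{Z_{N+1}^2}
=\frac{\av{\iint e^{-\Gamma g(x-y)}b(x)b(y)}}{\av I^2}\geq1-\frac CR .
\end{equation}
This gives $\mu_{N+2}-\mu_{N+1}\leq C/R$.

It remains to bound the positive part of $\phi$. Let $\phi_i$ be the value of
$\phi$ at $x_i$ without the contribution of particle $i$. Integration over that
particle gives, for any unit ball $B$,
\begin{equation}
\av{\sum_{x_i\in B}e^{\Gamma\phi_i}}\leq
|B|\,\frac{Z_{N-1}}{Z_N}\,e^{-3\Gamma R^2/2}\lesssim1 . \label{delete}
\end{equation}
Let $\eta$ be a smooth radial probability density supported in $r\leq1/2$, and let
$\phi_\eta=\eta*\phi$. The mean of $\phi$ over $B(x_i,1)$ is at most $\phi_i+C$.
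Hence, whenever $|x-x_i|\leq1/2$,
\begin{equation}
\phi_\eta(x)\lesssim\int_{B(x_i,1)}\phi_+\lesssim1+(\phi_i)_++\int_{B(x,2)}\phi_- .
\end{equation}
All exponential moments of $\phi_-$ are bounded. For a small fixed $\lambda>0$, the
Cauchy-Schwarz inequality, (\ref{delete}), and the bounds on $n_1$ and $n_2$
therefore give $\av{e^{\lambda\phi_\eta}\,\eta*\rho}\lesssim e^{-c(r-R)_+^2}$. The
function $m=\av{e^{\lambda\phi_\eta}}$ tends to $1$ at infinity, and Poisson's
equation shows that
\begin{equation}
\nabla^2m\geq4\pi\lambda\,(\eta*\nu)\,m-Ce^{-c(r-R)_+^2}. \label{sub}
\end{equation}

Let $m_0$ be the potential of a neutral radial double layer, defined as follows.
For $r>R-1$, $-\nabla^2m_0=Ce^{-c(r-R)_+^2}$, and the compensating charge is
uniform in $R-2<r<R-1$. By Gauss's law, $m_0$ and $\nabla^2m_0$ are bounded
uniformly in $R$. Since $\eta*\nu=\nb$ for $r<R-1$, the function $m_0+K$ satisfies
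the reverse of (\ref{sub}) when the constant $K$ is large. The maximum principle
gives $m\leq m_0+K$, and so $\av{\phi_\eta^2}\lesssim1$. Finally,
\begin{equation}
|\phi-\phi_\eta|(x)\leq C+\sum_{|x_i-x|<1/2}g(x-x_i).
\end{equation}
The right side has bounded mean square because $n_1$ and $n_2$ are bounded. This
completes the proof of (\ref{bounds}).

\section{Energy of a Rearranged Configuration}
\label{apB}

\subsection{Energy density and stress}

The charges are smeared as in \cite{LN}. Let $E=-\nabla\phi_\eta$,
$v=g-\eta*\eta*g$, and $c_\eta=\frac12(\eta*\eta*g)(0)$. Then $0\leq v\leq g$, $v$
vanishes for $r>1$, and
\begin{equation}
J=\frac1{8\pi}\int|E|^2+\frac12\iint_{\neq}v(x-y)\,dq(x)\,dq(y)-c_\eta\int d\rho .
\label{smear}
\end{equation}
In particular $J\geq-CN$. Assigning the pair term to the point $x$ defines the
measure $\epsilon$. The stress is defined by
\begin{align}
\int S:\nabla\psi={}&\frac1{4\pi}\int\Big(E\otimes E-\frac12|E|^2\mathbb I\Big):\nabla\psi
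+\iint E(y)\cdot[\psi(y)-\psi(x)]\,\eta(y-x)\,dq(x)\,dy \notag\\
&+\frac12\iint_{\neq}[\psi(x)-\psi(y)]\cdot\nabla v(x-y)\,dq(x)\,dq(y), \label{S}
\end{align}
where each difference of $\psi$ is written as the integral of $\nabla\psi$ along
the segment joining the two points \cite{IK}.

With $B=B(x,4)$, both $\epsilon$ and $S$ are locally controlled by
\begin{equation}
\mathcal E(x)=|E(x)|^2+\big(|q|(B)\big)^2+\iint_{B\times B,\,\neq}g\,d|q|\,d|q| .
\end{equation}
Since $E=-(\nabla\eta)*\phi$, Eq.~(\ref{bounds}) gives $\av{\mathcal E}\lesssim1$.
At a large distance $h=r-R$ outside the ball, the particles in $B(x,h/2)$
contribute only $O(e^{-ch^2})$. The rest of $\phi$ is harmonic there and has
bounded mean square, so its gradient has mean square $O(h^{-2})$. This proves the
first part of (\ref{local}).

For the second part, define a smooth $\tau$ of compact support by
$\nabla\tau=-4\pi x\eta$. Fourier transformation gives
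\begin{equation}
v+x\cdot\nabla v=-2\,\eta*\tau\quad(x\neq0),\qquad(\eta*\tau)(0)=c_\eta .
\end{equation}
In $\int_Q(\epsilon+\tr S)$ the terms quadratic in $E$ cancel. The second term of
(\ref{S}) contributes $(4\pi)^{-1}\int_Q\nabla\phi_\eta\cdot\nabla(\tau*q)$. After
an integration by parts this is $\iint_{x\in Q}(\eta*\tau)(x-y)\,dq\,dq$, with the
diagonal included. The terms containing $v$ cancel its off-diagonal part, and
$-c_\eta\rho(Q)$ cancels its diagonal. Each step leaves only terms within a fixed
distance of $\partial Q$, of mean absolute value $O(\ell^2)$.

\subsection{A single branch}

Let $X=x+\psi$ and $\chi$ be the map and weight of a branch, and let $X_\#$ denote
the transport of a charge distribution by $X$. Poisson's equation gives
\begin{equation}
4\pi\,\eta*(\chi q)=\nabla\cdot K-\eta*(\phi\nabla^2\chi),\qquad
K=\eta*(\phi\nabla\chi-\chi\nabla\phi). \label{K}
\end{equation}
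Here $K=E$ on $\Omega$. The form $K=2\eta*(\phi\nabla\chi)-(\nabla\eta)*(\chi\phi)$
shows that $\av{|K|^2}\lesssim1$ everywhere.

Smearing and transport do not commute, and the difference is a divergence. With
$X_t=x+t\psi$, define
$\omega_t(y,x)=\det\nabla X_t(y)\,\eta\big(X_t(y)-X_t(x)\big)$. It obeys the
continuity equation $\partial_t\omega_t=\nabla_y\cdot j_t$, where
$j_t=\omega_t\,[\nabla X_t(y)]^{-1}[\psi(y)-\psi(x)]$. Define
\begin{align}
G(y)&=4\pi\int_0^1dt\int j_t(y,x)\,\chi(x)\,dq(x) \notag\\
&=4\pi\int\eta(y-x)[\psi(y)-\psi(x)]\,\chi(x)\,dq(x)
+O\big(\kappa^2\mathcal E^{1/2}\big). \label{G}
\end{align}
In particular $|G|\lesssim\kappa\mathcal E^{1/2}$. Vector fields are transported by
the Piola rule $P[K]\circ X=(\nabla X)K/\det\nabla X$, for which
$\nabla\cdot P[K]=X_\#(\nabla\cdot K)$. Then
\begin{equation}
4\pi\,\eta*X_\#(\chi q)=\nabla\cdot P[K+G]-X_\#\big[\eta*(\phi\nabla^2\chi)\big].
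\label{div}
\end{equation}
On $\Omega$ the field energy density, in the original coordinates, is
\begin{equation}
\frac{|(\nabla X)(E+G)|^2}{8\pi\det\nabla X}=\frac{|E|^2}{8\pi}
+\frac1{4\pi}\Big(E\otimes E-\frac12|E|^2\mathbb I\Big):\nabla\psi
+\frac{E\cdot G}{4\pi}+O(\kappa^2\mathcal E). \label{field}
\end{equation}
The short range interaction vanishes for $|x-y|>2$, and otherwise
\begin{equation}
v\big(X(x)-X(y)\big)=v(x-y)+[\psi(x)-\psi(y)]\cdot\nabla v(x-y)
+O\big(\kappa^2g(x-y)\big). \label{pair}
\end{equation}
The linear terms of (\ref{field}) and (\ref{pair}) are those of (\ref{S}).

By Thomson's principle, the Coulomb energy of a charge distribution is at most the
energy of any field with the correct divergence. For $\chi=1$ this gives
$J_t\leq J+t\int S:\nabla\psi+t^2\mathcal R$, with $\mathcal R$ independent of $t$
and $\av{\mathcal R}\lesssim\int\kappa^2$. Since $J_t$ is smooth in $t$ and the
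inequality holds for both signs of $t$, Eq.~(\ref{stress}) follows.

\subsection{Joining the branches}

Apply (\ref{smear}) to a target ball and average over the choices of branch. The
mean charge is $\mathsf E\widetilde q=\sum_\alpha X_{\alpha\#}(\chi_\alpha q)$.
Recall that the seams have volume $\lesssim w\ell^2=\ell^{13/5}$.

The mean short range energy is a sum over pairs of branches, with kernel
$\chi_\alpha(x)\chi_\beta(y)\,v\big(X_\alpha(x)-X_\beta(y)\big)$. By condition (i),
terms with $\alpha\neq\beta$ vanish unless $x$ is in a seam. All terms involving a
seam have mean absolute value $O(w\ell^2)$, because $n_1$ and $n_2$ are bounded and
$v$ is integrable. The others are given by (\ref{pair}). The self energy term
equals $-c_\eta\sum_\alpha\rho(\Omega_\alpha)$, up to a seam term of the same order.

The choices made by different particles are independent. The mean field energy is
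therefore that of $\eta*\mathsf E\widetilde q$, plus one variance term for each
particle. Each such term is at most $c_\eta$, and vanishes for a particle outside
the seams. Their sum again has mean $O(w\ell^2)$.

By (\ref{div}), the field $K_1=\sum_\alpha P_\alpha[K_\alpha+G_\alpha]$ accounts for
$\eta*\mathsf E\widetilde q$ except for the residual charge
\begin{equation}
\sigma=-\frac1{4\pi}\sum_\alpha X_{\alpha\#}\big[\eta*(\phi\nabla^2\chi_\alpha)\big],
\qquad\av{\int\sigma^2}\lesssim\frac{\ell^2}{w^3}.
\end{equation}
This is the step that requires the pointwise bound on $\av{\phi^2}$. On
$X_\alpha(\Omega_\alpha)$ only branch $\alpha$ contributes to $K_1$, and its energy
is given by (\ref{field}). The rest of the target is covered by images of seams,
and contributes $O(w\ell^2)$ in mean.

To supply the field of $\sigma$, let $0$ label the unbounded branch. Define
$\Psi=g*\big[(X_0^{-1})_\#\sigma\big]$ and $K_2=-P_0[\nabla\Psi]$. Then $K_1+K_2$
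has the correct divergence. By (iii) the source of $\Psi$ has diameter $O(\ell)$,
so
\begin{equation}
\av{\int|K_2|^2}\lesssim\av{\int|\nabla\Psi|^2}\lesssim\ell^2\av{\int\sigma^2}
\lesssim\ell^{11/5}.
\end{equation}
The cross term $\int K_1\cdot K_2$ is evaluated in the coordinates of branch $0$.
Choose a sphere of radius $C\ell$ containing the seams and the bounded branches in
its inner half. Inside it, the Cauchy-Schwarz inequality gives a mean
$O(\ell^{3/2}\ell^{11/10})=O(\ell^{13/5})$. Outside it, the integrand is
\begin{equation}
\nabla\phi_\eta\cdot\nabla\Psi+O\big(\kappa_0^2\mathcal E+|\nabla\Psi|^2\big).
\end{equation}
Let $\vartheta$ be a smooth cutoff equal to $0$ in the inner half of the sphere and
to $1$ outside the sphere. Since $\Psi$ is harmonic on its support,
$\int\nabla(\vartheta\phi_\eta)\cdot\nabla\Psi=0$. The exterior integral of
$\nabla\phi_\eta\cdot\nabla\Psi$ thus reduces to an integral inside the sphere,
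which again has mean absolute value $O(\ell^{13/5})$. Thomson's principle applied
to $K_1+K_2$ now gives (\ref{cut}).

\end{document}
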